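\documentclass[a4paper,12pt]{article}
\usepackage[margin=2.45cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
\newcommand{\om}{\underline{\omega}}
\newcommand{\pl}{\partial}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cK}{\mathcal{K}}

\begin{document}

\begin{center}
{\LARGE\bf On the convergence of the hypersymplectic flow}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We show that the hypersymplectic flow on a closed $4$-manifold exists for all time and converges exponentially to a hyperk\"ahler triple, provided the initial triple either has a circle symmetry or is pointwise pinched by a universal constant.
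\end{abstract}

\section{Introduction}

Hypersymplectic structures lie between four-dimensional symplectic topology and $G_2$ geometry. Such a structure on a closed, connected $4$-manifold $X$ is a triple $\om=(\omega_1,\omega_2,\omega_3)$ of closed $2$-forms, every non-zero linear combination of which is symplectic. It determines a volume form $\mu$ and a positive definite matrix-valued function $Q$ by
\[
\omega_i\wedge\omega_j=2Q_{ij}\,\mu,\qquad \det Q=1,
\]
as well as a metric $g$ with volume form $\mu$ for which the $\omega_i$ are self-dual. The triple is hyperk\"ahler when $Q=I$. After a constant linear change of the triple we may assume that it is \emph{normalized}, meaning that $\int_XQ\,\mu=I$. Donaldson \cite{D1} conjectured that every normalized triple can be deformed to a hyperk\"ahler one through cohomologous hypersymplectic structures.

Fine and Yao \cite{FY1,FY2} proposed that a canonical such deformation is given by the \emph{hypersymplectic flow}
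\begin{equation}\label{flow}
\pl_t\om=d\tau,\qquad \tau=Q\,d^*(Q^{-1}\om),
\end{equation}
which is the reduction to $X$ of Bryant's $G_2$-Laplacian flow on $X\times T^3$. The problem is to show that \eqref{flow} exists for all time and converges. Fine and Yao proved that it continues as long as $\tau$ is bounded. To our knowledge, convergence has been established in three situations. The first is that of triples on $T^4$ with a $T^3$ symmetry, where there is a single space variable. Huang, Wang and Yao \cite{HWY} treated a diagonal ansatz, and Fine, He and Yao \cite{FHY1} treated triples in symmetric normal form. The second is that of triples made from a K\"ahler form and a holomorphic volume form, where Picard and Suan \cite{PS} reduce the flow to a scalar Monge--Amp\`ere flow. The third is the stability theorem of Lotay and Wei \cite{LW2}, for data which are close to a given torsion-free structure together with their derivatives. For triples with only a circle symmetry, Fine, He and Yao \cite{FHY2} constructed an isotopy without using the flow, and showed that $X$ must be $T^4$. We solve the convergence problem for all such triples, and for all pointwise pinched triples on any $X$.

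\begin{Theorem}\label{main}
There is a universal constant $\epsilon_0>0$ with the following property. Let $\om$ be a normalized hypersymplectic structure on a closed, connected $4$-manifold, and suppose that either
\begin{enumerate}
\item[(a)] $\om$ is invariant under a non-trivial circle action, or
\item[(b)] $Q\leq(1+\epsilon_0)I$ at every point.
\end{enumerate}
Then the flow \eqref{flow} starting at $\om$ exists for all time, and converges exponentially in $C^\infty$ to a hyperk\"ahler triple cohomologous to $\om$.
\end{Theorem}

There is no smallness assumption in (a). In (b), which covers $K3$ surfaces, nothing is assumed about the derivatives of $\om$, the curvature or the injectivity radius. We do not prove convergence for arbitrary initial data.

The strategy is taken from the work of Collins and Jacob \cite{CJ} on the Sasaki--Ricci flow, which in turn follows Phong and Sturm. There a monotone, coercive functional gives an integral estimate. Moser iteration, with a Sobolev inequality that is uniform along the flow, turns this into a $C^0$ estimate, and the $C^0$ estimate implies convergence. The flow \eqref{flow} is a system with no scalar potential, so we first need functions to which the iteration applies. They come from the following maximum principle, which requires neither (a) nor (b).

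\begin{Theorem}\label{maxp}
Along any hypersymplectic flow on a closed manifold, $\max_XQ(v,v)$ is non-increasing for every $v\in\mathbb R^3$. In particular $Q$ and $Q^{-1}$ are uniformly bounded.
\end{Theorem}

Under $T^3$ symmetry, bounds for $Q$ appear in \cite{HWY,FHY1}. Theorem \ref{maxp} is also an analogue of the minimum principle for the norm of the $3$-form along the Type IIA flow \cite{FPPZ}. The uniform Sobolev inequality in case (a) rests on the observation that, in moment map coordinates, the volume density solves the adjoint of a uniformly elliptic equation.

Section 2 collects the evolution equations and the results which we quote. In Section 3 we prove Theorem \ref{maxp}, show that a $C^0$ estimate for $Q-I$ implies convergence, and then obtain that estimate by Moser iteration.

\section{Preliminaries}

Write $\Box=\pl_t-\Delta_{g(t)}$. We regard $Q$ as a map to the symmetric space $SL(3,\mathbb R)/SO(3)$, with metric $\tr(Q^{-1}dQ\,Q^{-1}dQ)$, and understand $|dQ|$ and $\nabla dQ$ in this sense. We set $|\tau|^2=(Q^{-1})_{ij}\langle\tau_i,\tau_j\rangle$.

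The flow commutes with the action of $SL(3,\mathbb R)$ on triples, and this action does not change $g$. Thus we may compute at a point where $Q=I$. At such a point $\omega_i=g(I_i\cdot,\cdot)$ for anticommuting orthogonal complex structures $I_i$. Since the $\omega_i$ are closed and self-dual, we have there
\begin{equation}\label{tau}
\tau_i=\sum_jI_j\,dQ_{ij}.
\end{equation}

\begin{Theorem}[Fine--Yao \cite{FY1}]\label{FY}
The flow \eqref{flow} has a unique smooth solution on a maximal interval $[0,T_{\max})$. If $T_{\max}<\infty$, then $|\tau|$ is unbounded. Along the flow $\pl_t\mu=\frac13|\tau|^2\mu$, and
\begin{align}
\Box Q_{ij}&=-(Q^{-1})_{kl}\langle dQ_{ik},dQ_{lj}\rangle+\langle\tau_i,\tau_j\rangle-\tfrac13|\tau|^2Q_{ij},\label{Qeq}\\
\pl_tg&=-2Ric+S,\qquad |S|\leq C|dQ|^2,\label{geq}
\end{align}
where $C$ is universal.
\end{Theorem}

By uniqueness, symmetries are preserved. The trace of \eqref{geq} shows that the scalar curvature satisfies $|R|\leq C|dQ|^2$.

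Let $\cK_\Lambda$ be the compact set of positive matrices $Q\leq\Lambda I$ with determinant one. Suppose that $Q$ takes values in $\cK_\Lambda$, and allow constants to depend on $\Lambda$. We can write $\nabla\omega_i=A_{ij}\otimes\omega_j$. At a point where $Q=I$, the symmetric part of $A$ is $\frac12dQ$, and the equations $d\omega_i=0$ determine the skew part from the symmetric part. Hence $\nabla\om$ is linear in $dQ$, with coefficients depending on $\om$, and
\begin{equation}\label{nabla}
|\tau|+|\nabla\om|\leq C|dQ|,\qquad |\nabla\tau|\leq C\big(|\nabla dQ|+|dQ|^2\big).
\end{equation}
Equation \eqref{Qeq} is the harmonic map heat flow with a source $B$ which is quadratic in $\tau$. In its Bochner formula the Ricci term cancels by \eqref{geq}, so \eqref{nabla} gives
\begin{equation}\label{bochner}
\Box|dQ|^2\leq-2|\nabla dQ|^2+2|\nabla B||dQ|+C|dQ|^4\leq-|\nabla dQ|^2+C|dQ|^4.
\end{equation}
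We also need the Shi-type estimates of Lotay and Wei \cite{LW1}, reduced to $X$ as in \cite{FY1}.

\begin{Theorem}\label{shi}
Let $K=|Rm|+|\nabla dQ|+|dQ|^2$. If $Q\in\cK_\Lambda$ and $K\leq r^{-2}$ on $X\times[t-r^2,t]$, then $|\nabla^kRm|+|\nabla^{k+2}\om|\leq C(k,\Lambda)r^{-k-2}$ at time $t$, for all $k\geq0$.
\end{Theorem}

\subsection{Circle actions on hypersymplectic manifolds}

Suppose that the flow is invariant under a circle action. We may assume that the action is effective, with generator $\xi$ of period one. The following description, which extends the Gibbons--Hawking ansatz, is essentially contained in \cite{D2,FHY2}.

\begin{Lemma}\label{GH}
The action is free. There are a lattice $\Gamma\subset\mathbb R^3$ and diffeomorphisms $x(t):X/S^1\to\mathbb R^3/\Gamma$ with $dx_i=\iota_\xi\omega_i$ and $\dot x_i=-\tau_i(\xi)$. If $V=|\xi|^{-2}$, then invariant functions satisfy
\begin{equation}\label{coords}
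\int_Xf\mu=\int fV\,dx,\qquad|\nabla f|^2=V^{-1}Q_{ij}f_if_j,\qquad\Delta f=V^{-1}\pl_i(Q_{ij}f_j),
\end{equation}
where $f_i=\pl_if=\pl f/\pl x_i$. Moreover $\pl_i\pl_j(Q_{ij}V)=0$ at each time.
\end{Lemma}

\begin{proof}
The stabilizer of a point acts faithfully on the tangent space through $SU(2)$, and fixes $\xi$. If it is non-trivial, then $\xi$ vanishes at the point and the action is locally the Hopf action. Let $\theta$ be a connection form away from the zeros of $\xi$, so that $d\theta\wedge d\theta=0$. The integral of $\theta\wedge d\theta$ over a small sphere around a zero is $\pm1$, with the same sign at each zero. By Stokes' theorem there are no zeros.

The forms $\iota_\xi\omega_i$ give a closed coframe on the compact manifold $X/S^1$. Integrating them identifies this manifold with $\mathbb R^3/\Gamma$, where $\Gamma$ is the group of periods. Since $\pl_t\iota_\xi\omega_i=-d(\tau_i(\xi))$, the lattice is independent of $t$ and we can take $\dot x_i=-\tau_i(\xi)$. We have $\langle dx_i,dx_j\rangle=V^{-1}Q_{ij}$ and $\iota_\xi\mu=\pm V\,dx$, which give \eqref{coords}. Finally, contracting with $\xi$ shows that
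\[
d(f_i\,\theta\wedge\omega_i)=-Q_{ij}f_{ij}\,\mu+\theta\wedge d\theta\wedge df.
\]
The last term is exact, so $\int Q_{ij}f_{ij}V\,dx=0$ for every $f$.
\end{proof}

\begin{Theorem}\label{FS}
Let $Q:\mathbb R^3\to\cK_\Lambda$ and $V>0$ be smooth, with $\pl_i\pl_j(Q_{ij}V)=0$. There are $q>3/2$, $\alpha>0$ and $C$, depending only on $\Lambda$, such that the averages over any ball $B$ satisfy
\[
\langle V^q\rangle_B^{1/q}\leq C\langle V\rangle_B,\qquad \langle V^{-\alpha}\rangle_B^{1/\alpha}\leq C\langle V\rangle_B^{-1},\qquad\langle V\rangle_{2B}\leq C\langle V\rangle_B.
\]
\end{Theorem}

With $q=3/2$ the first inequality is due to Fabes and Stroock \cite[\S2]{FS}. Gehring's lemma \cite{G} improves the exponent, and the other two inequalities follow from the first by the theory of $A_\infty$ weights \cite{CF}.

\subsection{Functionals along the flow}

The volume of $X$ is non-decreasing along the flow. For a normalized triple it is at most $\frac13\int_X\tr Q\,\mu=1$. We let $\lambda(t)$ be the first positive eigenvalue of $-\Delta_{g(t)}$, put $P(t)=\max_X|dQ|$, and denote Perelman's entropy by
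\[
W(t,\sigma)=\inf_{\int f^2\mu=1}\int_X\Big(\sigma\big(4|\nabla f|^2+Rf^2\big)-f^2\log f^2\Big)\mu-2\log(4\pi\sigma)-4 .
\]
For $s\leq t$ and $\sigma\leq\sigma'$ we have
\begin{align}
W(t,\sigma')&\geq W(t,\sigma)-2\log(\sigma'/\sigma)-C\sigma'P(t)^2,\label{W1}\\
W(t,\sigma)&\geq W(s,\sigma+t-s)-C(\sigma+t-s)\int_s^tP^4\,dt'.\label{W2}
\end{align}
The first inequality is immediate. The second is Perelman's monotonicity formula \cite{P} with the error term found by G.~Chen \cite{C}. Indeed, let $\dot\sigma=-1$, let $(4\pi\sigma)^{-2}e^{-u}$ be a probability density solving the conjugate heat equation, and put $E=Ric+\nabla^2u-g/2\sigma$. By \eqref{geq}, the derivative of Perelman's functional is the mean of $2\sigma|E|^2-\sigma\langle S,E\rangle\geq-\sigma|S|^2/8$.

We use two standard facts. The first is Perelman's non-collapsing estimate \cite[\S13]{KL}: if $|R|\leq1$ and $W(t,\sigma)\geq-N$ for all $\sigma\leq1$, then
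\begin{equation}\label{vol}
\Vol B_{g(t)}(z,r)\geq c\,e^{-N}r^4\qquad\text{for all }z\in X,\ r\leq1,
\end{equation}
with $c$ universal. The second is Rothaus' lemma \cite[Proposition 5.1.3]{BGL}. Taking integrals with respect to $\mu/\Vol(X)$, it says that if $\int f^2\log f^2\leq a\int|\nabla f|^2+b$ whenever $\int f^2=1$, then also
\begin{equation}\label{rothaus}
\int f^2\log f^2\leq\Big(a+\frac{b+2}{\lambda}\Big)\int|\nabla f|^2\qquad\text{whenever }\int f^2=1 .
\end{equation}

\section{Convergence of the hypersymplectic flow}

We start with the estimates which hold for all initial data.

\begin{proof}[Proof of Theorem \ref{maxp}]
Work at a point where $Q=I$. The matrix $dQ$ is symmetric and trace-free, so \eqref{tau} gives $\sum_iI_i\tau_i=0$. Hence $|\tau_1|^2\leq2(|\tau_2|^2+|\tau_3|^2)$, that is, $|\tau|^2\geq\frac32|\tau_1|^2$. Put $a=|dQ_{11}|$ and $b=(|dQ_{12}|^2+|dQ_{13}|^2)^{1/2}$. Then $|\tau_1|\leq a+\sqrt2\,b$, and \eqref{Qeq} yields
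\begin{equation}\label{key}
\Box Q_{11}\leq-a^2-b^2+\tfrac12\big(a+\sqrt2\,b\big)^2\leq\sqrt2\,ab .
\end{equation}
By equivariance, the function $u=Q(v,v)$ satisfies $\Box u\leq|dQ||du|$ everywhere, for every $v$. The maximum principle now applies. The bound for $Q^{-1}$ follows because $\det Q=1$.
\end{proof}

From now on we fix $\Lambda\geq2$ such that $Q\in\cK_\Lambda$ along the flow. The positive constants $c,C$ depend only on $\Lambda$, whereas $c',C'$ may depend on the initial triple. For $M\in\cK_\Lambda$ and an integer $k\geq2$, define
\[
F_M=\tr\big((M^{-1}Q)^k\big)-3,\qquad F=F_I .
\]
Once $k$ is fixed, $F_M$ is comparable to $|Q-M|^2$, and $|\nabla F_M|^2\leq CF_M|dQ|^2$.

\begin{Lemma}\label{sub}
There are constants $k$, $A$ and $\epsilon_1>0$, depending only on $\Lambda$, such that:
\begin{enumerate}
\item[i)] $\Box F_M\leq-c|dQ|^2$.
\item[ii)] If $0<\epsilon\leq\epsilon_1$, then $Z=(F_M+A\epsilon)|dQ|^2$ satisfies $\Box Z\leq-c\,\epsilon^{-2}Z^2$ wherever $F_M\leq\epsilon$.
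\end{enumerate}
\end{Lemma}

\begin{proof}
By equivariance we may assume that $M=I$ and that $Q={\rm diag}(\ell_1,\ell_2,\ell_3)$ at the point considered, with all ratios $\ell_j/\ell_i$ at least $\rho=\rho(\Lambda)>0$. Put $a_i=|dQ_{ii}|/\ell_i$ and $b_i^2=\sum_{j\neq i}|dQ_{ij}|^2/(\ell_i\ell_j)$. Then $|dQ|^2=\sum(a_i^2+b_i^2)$, and \eqref{key} reads $\Box Q_{ii}\leq\sqrt2\,\ell_ia_ib_i$. Therefore
\begin{align*}
\frac1k\Box\tr Q^k&=\sum_i\ell_i^{k-1}\Box Q_{ii}-\sum_{i,j}\sum_{m=0}^{k-2}\ell_i^m\ell_j^{k-2-m}|dQ_{ij}|^2\\
&\leq\sum_i\ell_i^k\Big(\sqrt2\,a_ib_i-(k-1)a_i^2-\rho\,b_i^2\Big),
\end{align*}
where for $i\neq j$ we kept only the term $m=k-2$. Choosing $k\geq2+1/\rho$ proves {\it i}). Combining {\it i}) with \eqref{bochner}, we find that where $F_M\leq\epsilon$,
\[
\Box Z\leq-A\epsilon|\nabla dQ|^2+C\sqrt\epsilon\,|dQ|^2|\nabla dQ|-\big(c-C(1+A)\epsilon\big)|dQ|^4 .
\]
If we choose first $A$ large and then $\epsilon_1$ small, this is at most $-\frac c2|dQ|^4$. This proves {\it ii}).
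\end{proof}

We have no bound for the Ricci curvature at this stage. Nevertheless the Poincar\'e constant is controlled by $P$ alone.

\begin{Lemma}\label{gap}
For almost every $t$ we have $\frac{d}{dt}\lambda^{-1/2}\leq CP+CP^2\lambda^{-1/2}$.
\end{Lemma}

\begin{proof}
The metric is a pointwise function of $\om$. Hence $\pl_tg=\mathcal A*\nabla\tau$ for a tensor $\mathcal A$ with $|\mathcal A|\leq C$ and $|\nabla\mathcal A|\leq CP$, by \eqref{nabla}. Let $f$ be a first eigenfunction with $\|f\|_{L^2}=1$. Integration by parts gives
\[
\Big|\int_X\pl_tg(\nabla f,\nabla f)\,\mu\Big|\leq CP\lambda^{1/2}\|\nabla^2f\|_{L^2}+CP^2\lambda .
\]
By \eqref{geq} the same bound holds with $Ric$ in place of $\pl_tg$. Bochner's identity $\|\nabla^2f\|^2_{L^2}=\lambda^2-\int Ric(\nabla f,\nabla f)\mu$ then gives $\|\nabla^2f\|_{L^2}\leq C(\lambda+P\lambda^{1/2})$. The function $\lambda$ is locally Lipschitz. Where it is differentiable, its derivative is that of the Rayleigh quotient of $f$, namely
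\[
\dot\lambda=\int_X\Big(-\pl_tg(\nabla f,\nabla f)+\tfrac13|\tau|^2\big(|\nabla f|^2-\lambda f^2\big)\Big)\mu\geq-CP\lambda^{3/2}-CP^2\lambda .\qedhere
\]
\end{proof}

The next proposition reduces convergence to a $C^0$ estimate.

\begin{prop}\label{pinched}
There is a universal $\epsilon_0>0$ such that the conclusion of Theorem \ref{main} holds for every normalized triple with $Q\leq(1+\epsilon_0)I$.
\end{prop}

\begin{proof}
Take $\Lambda=2$, so that $c$ and $C$ are universal. Let $\epsilon\leq\min(\epsilon_1,1)$ be a small universal constant, to be fixed in Step 1, and choose $\epsilon_0$ so that $F\leq\epsilon$ initially. By Lemma \ref{sub} and the maximum principle, $m(t)=\max_XF$ is non-increasing, and
\begin{equation}\label{grad}
P(t)^2\leq\frac{C\,m(s)}{t-s}\qquad\text{for }0\leq s<t .
\end{equation}
In particular $P^2\leq C\epsilon/t$, and $T_{\max}=\infty$ by Theorem \ref{FY}.

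\medskip\noindent{\it Step 1: $m$ and $P$ decay exponentially.}
Let $N(t)$ be the least number $N\geq1$ such that $W(s,\sigma)\geq-N$ for $2\leq s\leq t$ and $\sigma\leq1$. For $\sigma\leq t$, inequalities \eqref{W2} and \eqref{W1} give
\[
W(t,\sigma)\geq W(t/2,\sigma+t/2)-C\geq W(t/2,t/2)-C .
\]
Iterating, we obtain $N(t)\leq C\log t+C'$.

Let $y(t)=\int_XF\mu$. The mean value of $Q$ is a multiple $aI$ of the identity. Since $1$ lies between the extreme eigenvalues of $Q$, we have $|a-1|\leq|Q-aI|$ at each point, and so $F\leq C|Q-aI|^2$. For small $\epsilon$, Lemma \ref{sub} and the Poincar\'e inequality give
\begin{equation}\label{y}
\dot y=\int_X\big(\Box F+\tfrac13|\tau|^2F\big)\mu\leq-c\int_X|dQ|^2\mu\leq-c\lambda y .
\end{equation}
For large $t$ the function $F$ is $1$-Lipschitz and $|R|\leq1$. Applying \eqref{vol} to the ball of radius $m/2$ around a maximum point of $F$, we get
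\begin{equation}\label{my}
m^5\leq Ce^{N}y .
\end{equation}
For small $\epsilon$, Lemma \ref{gap} gives $\frac d{dt}\lambda^{-1/2}\leq C\sqrt{\epsilon/t}+\lambda^{-1/2}/(4t)$. Thus $\lambda^{-1/2}\leq C\sqrt{\epsilon t}+C't^{1/4}$ for $t\geq1$, and $\lambda\geq c/(\epsilon t)$ for large $t$. By \eqref{y} and \eqref{my} we have $m^5\leq C't^{C-c/\epsilon}$. We fix $\epsilon$ so that the exponent is at most $-15$. Then \eqref{grad}, with $s=t/2$, gives $P\leq C't^{-2}$. A second application of Lemma \ref{gap} now shows that $\lambda\geq c'$. Hence $y$, $m$ and $P$ decay exponentially, by \eqref{y}, \eqref{my} and \eqref{grad}.

\medskip\noindent{\it Step 2: $N$ is bounded.}
Let $t$ be large and $s\in[t/2,t]$. The volume is bounded above and below, so $W(s,1)\geq-N(t)$ gives the hypothesis of \eqref{rothaus} at time $s$, with $a=4$ and $b=N(t)+C'$. As $\lambda\geq c'$, there is a scale $\sigma_*=C'N(t)\geq1$ such that
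\[
W(s,\sigma')\geq-2\log\sigma'-C'\qquad\text{for }\sigma_*\leq\sigma'\leq t .
\]
Since $N(t)=O(\log t)$, we may take $s=t-\sigma_*$. Then \eqref{W2} gives $W(t,\sigma)\geq-2\log N(t)-C'$ for all $\sigma\leq1$. Because $N$ is non-decreasing, it follows that $N(t)\leq2\log N(t)+C'$. So $N$ is bounded.

\medskip\noindent{\it Step 3: the quantity $K$ of Theorem \ref{shi} is bounded.}
Here we use the blow-up argument of \cite{FY1}. If $K$ is unbounded, choose $(z_j,t_j)$ with $r_j^{-2}:=K(z_j,t_j)=\max_{X\times[0,t_j]}K\to\infty$. Then $t_j\to\infty$. By Theorem \ref{shi}, Step 2 and \eqref{vol}, a subsequence of $(X,r_j^{-2}\om(t_j),z_j)$ converges smoothly to a complete manifold with Euclidean volume growth. By Step 1 the limit has $Q=I$. It is therefore hyperk\"ahler, with $|Rm|=1$ at the base point.

A complete Ricci-flat $4$-manifold with Euclidean volume growth is ALE \cite{CN,BKN}. A non-flat hyperk\"ahler ALE space contains a sphere of self-intersection $-2$ whose three periods are not all zero \cite{K}. We thus obtain classes $a_j\in H^2(X,\mathbb Z)$ with $a_j^2=-2$, for which the vectors $a_j\cdot[\om]\in\mathbb R^3$ are non-zero and of size $O(r_j^2)$.

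On the other hand, $(X,\omega_1)$ is a closed symplectic $4$-manifold with $c_1=0$, so $b^+(X)\leq3$ \cite{B,L}. The fixed classes $[\omega_i]$ therefore span a maximal positive subspace of $H^2(X,\mathbb R)$. The components of the $a_j$ in this subspace are bounded. Since $a_j^2=-2$, so are their components in its negative definite complement. Hence the $a_j$ take only finitely many values, a contradiction.

\medskip
By Steps 2 and 3 and Theorem \ref{shi}, the metrics $g(t)$ have uniformly bounded geometry, and each $\nabla^k\tau$ is bounded. Since $|\tau|\leq CP$ decays exponentially, interpolation shows that each $\nabla^k\tau$ does too. The same is then true of $\nabla^k\pl_tg$ and $\nabla^k\pl_t\om$. Integrating in time, we see that $g(t)$ and $\om(t)$ converge exponentially in $C^\infty$. The limit is a cohomologous hypersymplectic triple with $Q=I$.
\end{proof}

We now assume that the flow is invariant under a circle action, and use the coordinates of Lemma \ref{GH}. Balls $B_r$, the gradient $D$ and all integrals below are Euclidean. By \eqref{coords}, $V|dQ|^2$ is comparable to $|DQ|^2$, and $V|\dot x|\leq C|DQ|$. The operator $\cL=V\Box$ satisfies
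\begin{equation}\label{chain}
\cL F_M\leq-c_0|DQ|^2,\qquad\cL\phi(w)=\phi'(w)\cL w-\phi''(w)Q_{ij}w_iw_j,
\end{equation}
with $c_0=c_0(\Lambda)$. For an invariant function $G\geq0$ and a cutoff $\eta(x,t)\geq0$, we have
\begin{equation}\label{identity}
\frac d{dt}\int\eta^2GV=\int\Big(\eta^2\big(\cL G+\tfrac13V|\tau|^2G\big)-2\eta\,Q_{ij}\eta_iG_j+2\eta(\eta_t+\eta_i\dot x_i)GV\Big).
\end{equation}
Hence there is $C_0=C_0(\Lambda)$ such that
\begin{equation}\label{energy}
\frac d{dt}\int\eta^2GV\leq\int\Big(\eta^2\big(\cL G+C_0G|DQ|^2\big)+C_0\eta|D\eta|\big(|DG|+G|DQ|\big)+2\eta\eta_tGV\Big).
\end{equation}
In particular, if $G_0=e^{(C_0+2)F/c_0}$ and $\eta=\eta(x)$, then
\begin{equation}\label{energy0}
\frac d{dt}\int\eta^2G_0V+\int\eta^2|DQ|^2\leq C\int|D\eta|^2 .
\end{equation}

No upper bound for $V$ is available, so we adapt the parabolic cylinders to $V$, as is done for weighted parabolic equations \cite{CS}. Given $(x_0,t_0)$ and a small constant $\gamma=\gamma(\Lambda)$, set
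\[
T(r)=\frac\gamma r\int_{B_r(x_0)}V(\cdot,t_0),\qquad\mathcal C_r=B_r(x_0)\times[t_0-T(r),t_0].
\]
We only consider $r$ such that $B_{2r}$ embeds in $\mathbb R^3/\Gamma$ and $T(r)\leq t_0$. To \emph{rescale} $\mathcal C_r$, we replace $x$, $t$, $V$, $\cL$ by $(x-x_0)/r$, $(t-t_0)/T(r)$, $r^2V/T(r)$, $r^2\cL$. This preserves \eqref{chain} and \eqref{energy}. It takes $\mathcal C_r$ to $\Omega_1$, where $\Omega_\rho=B_\rho\times[-\rho,0]$. The following lemma contains the uniform Sobolev inequality.

\begin{Lemma}\label{sobolev}
There are $\gamma,\beta>0$, depending only on $\Lambda$, such that on every rescaled cylinder, for all $t\in[-1,0]$ and $\varphi\in W^{1,2}_0(B_1)$:
\begin{align*}
i)\qquad&\int_{B_1}\big(V^q+V^{-\alpha}\big)\leq C,\qquad\int_{\Omega_1}|DQ|^2\leq C,\\
ii)\qquad&\int_{B_1}|\varphi|^{2+2\beta}(1+V)\leq C\Big(\int_{B_1}\varphi^2V\Big)^\beta\int_{B_1}|D\varphi|^2 .
\end{align*}
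\end{Lemma}

\begin{proof}
We work first before rescaling. Let $\eta$ be a standard cutoff for $B_r\subset B_{2r}$, and put $v(t)=\int\eta^2V$. By Theorem \ref{FS}, $v(t)$ is comparable to $\int_{B_r}V(\cdot,t)$. Since $1\leq G_0\leq C$, integrating \eqref{energy0} gives
\begin{equation}\label{mass}
v(t_0)+\int_t^{t_0}\!\!\int\eta^2|DQ|^2\leq Cv(t)+Cr(t_0-t).
\end{equation}
For small $\gamma$ this implies $v(t)\geq c\,v(t_0)$ on $[t_0-T(r),t_0]$. Next, \eqref{identity} with $G=1$ gives $\dot v\geq-\kappa\int\eta^2|DQ|^2-Cr/\kappa$ for any $\kappa>0$. Integrating this and using \eqref{mass} with $\kappa$ small, we get $v(t)\leq2v(t_0)+Cr(t_0-t)$. So $v(t)$ is comparable to $rT(r)$ on the whole interval. Now {\it i}) follows from Theorem \ref{FS} and \eqref{mass}.

For {\it ii}), write the integrand as $\varphi^2\cdot(\varphi^2V)^\beta\cdot(V^{-\beta}+V^{1-\beta})$. Apply H\"older's inequality with exponents $3$, $1/\beta$ and $q'=(\frac23-\beta)^{-1}$, and use the embedding $W_0^{1,2}\subset L^6$. Because $q>3/2$, we can choose $\beta$ so small that $q'\leq q$ and $\beta q'\leq\alpha$. The third factor is then bounded by {\it i}).
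\end{proof}

Fix $H=H(\Lambda)$ such that $F_M+1\leq H$ for all $M\in\cK_\Lambda$, and let $c_1=c_0/H$. We call a smooth function $w\geq0$ on $\Omega_1$ \emph{admissible} if $\cL w\leq-c_1w|DQ|^2$. By \eqref{chain} each $F_M$ is admissible, and so are its positive multiples and its positive integer powers. Fix an integer $p_0\geq\max(2,2C_0/c_1)$.

\begin{prop}\label{moser}
There is $b=b(\Lambda)>0$ such that every admissible $w\leq1$ satisfies
\[
\sup_{\Omega_{\rho/2}}w\leq C(\Lambda,\rho)\Big(\max_{-\rho\leq t\leq0}\int_{B_\rho}wV\Big)^b\qquad\text{for }0<\rho\leq1 .
\]
\end{prop}

\begin{proof}
Let $p\geq p_0$ and $u=w^{p/2}$. By \eqref{chain}, $\cL u^2\leq-2C_0u^2|DQ|^2-c|Du|^2$. Thus \eqref{energy} with $G=u^2$ gives
\[
\frac d{dt}\int\eta^2u^2V+c\int|D(\eta u)|^2\leq C\int u^2\big(|D\eta|^2+\eta|\eta_t|V\big),
\]
with constants independent of $p$. Let $d\nu=(1+V)\,dx\,dt$ and $\rho/2\leq\rho''<\rho'\leq\rho$. Choose $\eta$ equal to $1$ on $\Omega_{\rho''}$ and vanishing near the parabolic boundary of $\Omega_{\rho'}$. Integrating in time and applying Lemma \ref{sobolev} {\it ii}) to $\eta u$, we obtain
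\[
\Big(\int_{\Omega_{\rho''}}w^{p(1+\beta)}d\nu\Big)^{\frac1{1+\beta}}\leq\frac{C}{(\rho'-\rho'')^2}\int_{\Omega_{\rho'}}w^p\,d\nu .
\]
Iteration with exponents $p_0(1+\beta)^j$ and radii $(1+2^{-j})\rho/2$ gives $\sup_{\Omega_{\rho/2}}w^{p_0}\leq C(\Lambda,\rho)\int_{\Omega_\rho}w^{p_0}d\nu$. Finally $w^{p_0}\leq w\leq w^a$ for $a=\alpha/(1+\alpha)$, and at each time
\[
\int_{B_\rho}w^a\leq\Big(\int_{B_\rho}wV\Big)^a\Big(\int_{B_\rho}V^{-\alpha}\Big)^{1-a}.
\]
The proposition follows with $b=a/p_0$.
\end{proof}

The first part of the next lemma adapts Moser's logarithmic estimate \cite{M}.

\begin{Lemma}\label{alternative}
On a rescaled cylinder, let $\mathcal E=\int_{-1}^0\int_{B_{1/2}}|DQ|$. Let $0<\epsilon<1$.
\begin{enumerate}
\item[i)] There are $\rho,\delta>0$, depending only on $\Lambda$ and $\epsilon$, such that if $\sup_{\Omega_{\rho/2}}F\geq\sup_{\Omega_1}F-\delta$, then $\mathcal E\leq\epsilon$.
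\item[ii)] If $\mathcal E\leq\epsilon$, then $F_M^{p_0}\leq C\epsilon^{b/3}$ on $\Omega_{1/8}$ for some $M\in\cK_\Lambda$.
\end{enumerate}
\end{Lemma}

\begin{proof}
By Lemma \ref{sobolev} {\it i}), the times in $[-\rho,0]$ contribute at most $C\sqrt\rho$ to $\mathcal E$. Fix $\rho\leq1/2$ so that this is at most $\epsilon/2$. For small $\delta$ put
\[
w=\log\frac{H}{\sup_{\Omega_1}F-F+\delta},\qquad L=\log\frac H\delta .
\]
Then $0\leq w\leq L$ on $\Omega_1$, and $\sup_{\Omega_{\rho/2}}w\geq L-\log2\geq L/2$. By \eqref{chain} we have $\cL w\leq-c_1e^w|DQ|^2-c|Dw|^2$, so $w/L$ is admissible. Proposition \ref{moser} gives a time $t_2\in[-\rho,0]$ at which $\int_{B_{1/2}}wV\geq a_1L$. Here and below, $a_1,a_2>0$ are independent of $\delta$.

Now apply \eqref{energy} to $G=w$, with a fixed cutoff $\eta(x)$ supported in $B_1$. Any fixed multiple of $w+w^2$ is at most $\frac12c_1e^w+C$, so
\begin{equation}\label{log}
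\frac d{dt}\int\eta^2wV+c\int\eta^2\big(|Dw|^2+e^w|DQ|^2\big)\leq C+C\int_{B_1}|DQ|^2 .
\end{equation}
The right side has bounded integral over $[-1,0]$. Take first a cutoff for $B_{1/2}\subset B_{3/4}$, and integrate from $t$ to $t_2$. This shows that $\int_{B_{3/4}}wV\geq a_1L-C$ for all $t\in[-1,-\rho]$. Since $V$ is bounded in $L^{3/2}$ and $(w/L)^3\leq w/L$, H\"older's inequality gives $\langle w\rangle_{B_{3/4}}\geq2a_2L$ at these times, once $L$ is large. Taking next a cutoff for $B_{3/4}\subset B_1$, we get
\[
\int_{-1}^0\int_{B_{3/4}}\big(|Dw|^2+e^w|DQ|^2\big)\leq CL .
\]
By the Poincar\'e inequality, the subset of $B_{3/4}\times[-1,-\rho]$ where $w\leq a_2L$ has measure at most $C/(a_2^2L)$. The Cauchy--Schwarz inequality, on this set and on its complement, yields
\[
\int_{-1}^{-\rho}\int_{B_{3/4}}|DQ|\leq\frac{C}{a_2\sqrt L}+C\sqrt L\,e^{-a_2L/2}.
\]
This is at most $\epsilon/2$ for small $\delta$, which proves {\it i}).

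For {\it ii}), choose $t_1\in[-1,-1/2]$ at which $\int_{B_{1/2}}|DQ|\leq2\epsilon$. By the Poincar\'e inequality, $Q(\cdot,t_1)$ takes a value $M$ such that $\int_{B_{1/2}}|Q-M|\leq C\epsilon$ at time $t_1$. Let $G=F_M^{p_0}$. H\"older's inequality gives $\int_{B_{1/2}}GV\leq C\epsilon^{1/3}$ at that time. If $\eta$ is a cutoff for $B_{1/4}\subset B_{1/2}$, the first term on the right of \eqref{energy} is non-positive, so
\[
\frac d{dt}\int\eta^2GV\leq C\int_{B_{1/2}}|DQ| .
\]
Hence $\int_{B_{1/4}}GV\leq C\epsilon^{1/3}$ for all $t\in[-1/2,0]$. Now apply Proposition \ref{moser} to $G/H^{p_0}$, with $\rho=1/4$.
\end{proof}

We combine the two parts by a pigeonhole argument of the kind used by Giaquinta and Giusti \cite{GG} for elliptic systems.

\begin{corollary}\label{continuity}
Fix $t_*\in(0,T_{\max})$. For every $\epsilon>0$ there is $r_\epsilon>0$ with the following property. For all $x_0$ and all $t_0\in[t_*,T_{\max})$, there is $M\in\cK_\Lambda$ such that
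\[
F_M\leq\epsilon\qquad\text{on }B_{r_\epsilon}(x_0)\times[t_0-r_\epsilon^2,t_0].
\]
Moreover $|dQ|\leq C'$ on $X\times[0,T_{\max})$.
\end{corollary}

\begin{proof}
We first bound $V$ from below. As $\xi$ is a Killing field, \eqref{geq} gives $\Box|\xi|^2=S(\xi,\xi)-2|\nabla\xi|^2$. As $\nabla\xi$ is skew, $|\nabla|\xi||^2\leq\frac12|\nabla\xi|^2$. Therefore $\Box\log|\xi|^2\leq C|dQ|^2$. By Lemma \ref{sub}, the sum of $\log|\xi|^2$ and a large multiple of $F$ is a subsolution. So $V\geq c'$, and $T(r)\geq c'r^2$.

H\"older's inequality and Theorem \ref{FS} give $T(\vartheta r)\leq C\vartheta^{2-3/q}\,T(r)$ for $\vartheta\leq1$, and the exponent is positive. Since the total volume is bounded, there is a small $r_0$, independent of $(x_0,t_0)$, with $T(r)\leq t_*$ for $r\leq r_0$. Given $\epsilon'\in(0,1)$, take $\rho$ and $\delta$ from Lemma \ref{alternative} {\it i}). Choose $\vartheta$ so small that rescaling $\mathcal C_r$ always takes $\mathcal C_{\vartheta r}$ into $\Omega_{\rho/2}$, and let $r_j=\vartheta^jr_0$. The numbers $\sup_{\mathcal C_{r_j}}F$ are non-increasing and lie in $[0,H]$. So for some $j\leq H/\delta$, the $j$-th of them exceeds the next by at most $\delta$. Both parts of Lemma \ref{alternative} then apply to $\mathcal C_{r_j}$, with $\epsilon'$ in place of $\epsilon$. For small $\epsilon'$ this proves the first assertion, because $r_j$ and $T(r_j)$ are bounded below independently of $(x_0,t_0)$.

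Now take $\epsilon=\epsilon_1$, and let $Z$ be as in Lemma \ref{sub}. Let $\eta(x,t)$ be a standard cutoff on the cylinder just found, equal to $1$ at $(x_0,t_0)$ and vanishing near the parabolic boundary. Since $V\geq c'$, Lemma \ref{GH} gives $|\nabla\eta|\leq C'$ and $|\Box\eta|\leq C'(1+|dQ|)$. At a positive maximum of $\eta^2Z$ we have
\[
0\leq\eta^2\Box Z+Z\big(2\eta\Box\eta+6|\nabla\eta|^2\big)\leq-c\,\eta^2Z^2+C'Z\big(1+\eta\sqrt Z\big).
\]
Hence $\eta^2Z\leq C'$, which bounds $|dQ|$ at $(x_0,t_0)$. On $[0,t_*]$ the bound is automatic.
\end{proof}

The main theorem now follows.

\begin{proof}[Proof of Theorem \ref{main}]
Case (b) is Proposition \ref{pinched}. In case (a), Corollary \ref{continuity} bounds $\tau$, so $T_{\max}=\infty$ by Theorem \ref{FY}. Inequality \eqref{energy0} with $\eta=1$ shows that
\[
\int_0^\infty\int_{\mathbb R^3/\Gamma}|DQ|^2\,dx\,dt<\infty .
\]
By Corollary \ref{continuity}, the maps $Q(\cdot,t)$ with $t\geq t_*$ are equicontinuous on $\mathbb R^3/\Gamma$. Hence they converge uniformly to a constant matrix along some sequence $t_j\to\infty$. This matrix has determinant one, and it is a multiple of $I$ because $\int_XQ\,\mu=I$ at all times. Thus $Q(\cdot,t_j)\leq(1+\epsilon_0)I$ for some $j$, and Proposition \ref{pinched} applies to the flow starting at time $t_j$.
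\end{proof}

We close with two remarks. First, the automorphism group of $\om$ is a closed group of isometries of $g$. It therefore contains a circle as soon as it is infinite, and case (a) applies. Second, by the correspondence in \cite{FY1}, Theorem \ref{main} shows that under (a) or (b) the Laplacian flow of the closed $G_2$-structure $ds^{123}-\sum_ids^i\wedge\omega_i$ on $X\times T^3$ (with the triple suitably oriented) exists for all time and converges exponentially to a torsion-free $G_2$-structure.

\begin{thebibliography}{99}
\small
\bibitem{BGL} D. Bakry, I. Gentil and M. Ledoux, \emph{Analysis and geometry of Markov diffusion operators}, Springer, 2014.
\bibitem{BKN} S. Bando, A. Kasue and H. Nakajima, \emph{On a construction of coordinates at infinity on manifolds with fast curvature decay and maximal volume growth}, Invent. Math. 97 (1989).
\bibitem{B} S. Bauer, \emph{Almost complex 4-manifolds with vanishing first Chern class}, J. Differential Geom. 79 (2008).
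\bibitem{CN} J. Cheeger and A. Naber, \emph{Regularity of Einstein manifolds and the codimension 4 conjecture}, Ann. of Math. 182 (2015).
\bibitem{C} G. Chen, \emph{Shi-type estimates and finite-time singularities of flows of $G_2$ structures}, Q. J. Math. 69 (2018).
\bibitem{CS} F. Chiarenza and R. Serapioni, \emph{A Harnack inequality for degenerate parabolic equations}, Comm. Partial Differential Equations 9 (1984).
\bibitem{CF} R. Coifman and C. Fefferman, \emph{Weighted norm inequalities for maximal functions and singular integrals}, Studia Math. 51 (1974).
\bibitem{CJ} T. C. Collins and A. Jacob, \emph{On the convergence of the Sasaki-Ricci flow}, arXiv preprint, 2011.
\bibitem{D1} S. K. Donaldson, \emph{Two-forms on four-manifolds and elliptic equations}, in Inspired by S. S. Chern, World Scientific, 2006.
\bibitem{D2} S. K. Donaldson, \emph{Boundary value problems in dimensions 7, 4 and 3 related to exceptional holonomy}, in Geometry and Physics, Vol. I, Oxford Univ. Press, 2018.
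\bibitem{FS} E. Fabes and D. Stroock, \emph{The $L^p$-integrability of Green's functions and fundamental solutions for elliptic and parabolic equations}, Duke Math. J. 51 (1984).
\bibitem{FPPZ} T. Fei, D. H. Phong, S. Picard and X. Zhang, \emph{Geometric flows for the Type IIA string}, Camb. J. Math. 9 (2021).
\bibitem{FHY1} J. Fine, W. He and C. Yao, \emph{Convergence of the hypersymplectic flow on $T^4$ with $T^3$-symmetry}, arXiv preprint, 2024.
\bibitem{FHY2} J. Fine, W. He and C. Yao, \emph{Hypersymplectic structures invariant under an effective circle action}, arXiv preprint, 2025.
\bibitem{FY1} J. Fine and C. Yao, \emph{Hypersymplectic 4-manifolds, the $G_2$-Laplacian flow, and extension assuming bounded scalar curvature}, Duke Math. J. 167 (2018).
\bibitem{FY2} J. Fine and C. Yao, \emph{A report on the hypersymplectic flow}, Pure Appl. Math. Q. 15 (2019).
\bibitem{G} F. W. Gehring, \emph{The $L^p$-integrability of the partial derivatives of a quasiconformal mapping}, Acta Math. 130 (1973).
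\bibitem{GG} M. Giaquinta and E. Giusti, \emph{On the regularity of the minima of variational integrals}, Acta Math. 148 (1982).
\bibitem{HWY} H. Huang, Y. Wang and C. Yao, \emph{Cohomogeneity-one $G_2$-Laplacian flow on the 7-torus}, J. Lond. Math. Soc. 98 (2018).
\bibitem{KL} B. Kleiner and J. Lott, \emph{Notes on Perelman's papers}, Geom. Topol. 12 (2008).
\bibitem{K} P. B. Kronheimer, \emph{A Torelli-type theorem for gravitational instantons}, J. Differential Geom. 29 (1989).
\bibitem{L} T.-J. Li, \emph{Quaternionic bundles and Betti numbers of symplectic 4-manifolds with Kodaira dimension zero}, Int. Math. Res. Not. (2006).
\bibitem{LW1} J. Lotay and Y. Wei, \emph{Laplacian flow for closed $G_2$ structures: Shi-type estimates, uniqueness and compactness}, Geom. Funct. Anal. 27 (2017).
\bibitem{LW2} J. Lotay and Y. Wei, \emph{Stability of torsion-free $G_2$ structures along the Laplacian flow}, J. Differential Geom. 111 (2019).
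\bibitem{M} J. Moser, \emph{A Harnack inequality for parabolic differential equations}, Comm. Pure Appl. Math. 17 (1964).
\bibitem{P} G. Perelman, \emph{The entropy formula for the Ricci flow and its geometric applications}, arXiv:math/0211159.
\bibitem{PS} S. Picard and C. Suan, \emph{Flows of $G_2$-structures associated to Calabi--Yau manifolds}, arXiv preprint, 2022.
\end{thebibliography}

\end{document}
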